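# A Non-Perturbative BPHZ Theorem for Subcritical Euclidean Field Theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that BPHZ renormalisation removes the ultraviolet cutoff from the Gibbs measure of every subcritical polynomial action for a distribution-valued bosonic field on a torus. The dimension, the order of the elliptic kinetic term, the number of components and the coupling constants are arbitrary, and the interaction may contain derivatives. The limit is always finite on bounded sets. Apart from a borderline case, it is normalisable exactly when the classical action is coercive, and we then also obtain bounds that are uniform in the volume. Large fields are handled by a Peierls argument for the effective measure, so that no maximum principle, convexity or cluster expansion is needed.

## 1 Introduction

The local solution theory for subcritical singular stochastic PDEs is now a general one [Hai14, BHZ19, BCCH21]. Its probabilistic input is the BPHZ theorem of [CH16], for which Hairer and Steele [HS24], following [LOTT24], gave a short proof based on the spectral gap inequality. One of the main motivations for this theory is the construction of Euclidean field theories, namely of measures of the form $e^{-S(\phi)}d\phi$. For these there has been no result of comparable generality. Power counting governs small fields, whereas a measure also sees large ones, and the resulting *large field problem* has been solved one class of models at a time.

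The classical examples are $P(\phi)_2$ [Nel66] and $\Phi^4_3$ [GJ73, BCG+80]; see [BG20, GH21] for modern treatments. Multi-component potentials are studied in [Nag23] in the regime where Wick ordering suffices, and a tamed version of the unstable $\Phi^3_3$ model in [OOT21]. In the full subcritical regime, a priori bounds for dynamics were obtained in [CMW23, EW24, CG25]. The closest result to ours is that of Duch, Gubinelli and Rinaldi [DGR23], who construct subsequential limits of the $\Phi^4$ model on $\mathbb R^3$ with kinetic term $(-\Delta)^s$ for $3/4<s\le1$.

In this article we prove a BPHZ theorem for the measures themselves. Compared with these works, it has the following features.

1. The interaction is an arbitrary subcritical polynomial in the field and its derivatives, and the kinetic term may have order greater than two. The latter is excluded in [DGR23] by the use of the maximum principle.
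2. On a torus we obtain convergence to a limit that does not depend on the regulator.
3. No sign condition is needed for convergence. Unstable theories such as $\Phi^3_5$ are obtained as $\sigma$-finite measures.
4. The limit is normalisable if a certain classical variational constant is positive, and it is not if that constant is negative.

In the normalisable case we also prove ultraviolet stability and tightness in infinite volume. We do not prove that the infinite volume limit points are non-Gaussian or reflection positive, which [DGR23] do for their model. We also do not study the Langevin dynamic, and gauge theories such as the one constructed in [BCHZ26] are not covered.

### 1.1 Structure of proof

We decompose the Gaussian field into scales and solve Polchinski's equation [Pol84, KKS92] to a high finite order. Truncated flows are used in this way in [Duc21, DGR23, GM24], and the associated stochastic equation in the scale parameter appears in [BG20, BBD24].

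At frequency $\Lambda$, typical Gaussian fields have size $\Lambda^\alpha$, while the interaction only competes with the kinetic term for fields of size $\Lambda^\sigma$. Subcriticality means that $\sigma>\alpha$. We call a field *small* if it is bounded by $\Lambda^\gamma$, for some $\gamma\in(\alpha,\sigma)$. On fields that are small at all frequencies above $\Lambda$, the truncated flow describes the measure up to a factor close to $1$. This already gives convergence on bounded sets.

To bound the total mass, we look at the *finest* scale at which the field is not small. At that scale the perturbative description is still valid. If $\gamma$ is close to $\sigma$, the field is nevertheless large enough for the classical action to dominate all loop corrections. A related choice of scale underlies [CMW23, CG25]. We then remove a bump from the field by a Cameron–Martin shift and show that this increases its weight by a large factor, in the spirit of Ruelle's superstability estimates [Rue76]. There are three difficulties.

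1. Tree-level corrections are not negligible by power counting. We show that the field is a low frequency function plus a remainder of Gaussian size, and arrange for tree-level corrections to vanish on low frequencies.
2. Coercivity is a global statement, but the shift has to be local. We localise it by De Giorgi's device of averaging over annuli.
3. The shift depends on the field. We choose it from a deterministic net whose entropy is much smaller than the gain in action.

### 1.2 Article Structure

Section 2 defines the counterterms and states our results. Section 3 bounds the effective potential, and Section 4 treats small fields and proves convergence. Section 5 contains the estimate on the classical action, which is used in Section 6 to control large fields. Section 7 deals with infinite volume. Two elementary lemmas are proved in the appendix.

### 1.3 Notation and Conventions

Fields are $\mathbb R^{\mathfrak n}$-valued and live on $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$ with $L\ge1$. We write $\phi=\sum_p\hat\phi(p)e^{ip\cdot x}$ and $\langle p\rangle=(1+|p|^2)^{1/2}$, and we identify Fourier multipliers with their symbols.

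Let $\chi$ be the square of a smooth, radial, non-increasing function that equals $1$ for $|p|\le1$ and $0$ for $|p|\ge2$. For $t\ge0$ set $\chi_t(p)=\chi(e^{-t}p)$. These multipliers are uniformly bounded on all Lebesgue spaces. We write $E_t$ for the space of real trigonometric polynomials with frequencies $|p|\le2e^t$. Given $\gamma>0$, we set
$$\|\phi\|_t=e^{-\gamma t}\|\phi\|_\infty,\qquad \|\phi\|_{-\gamma}=\sup_{t\ge0}e^{-\gamma t}\|\chi_t\phi\|_\infty .$$
The completion of the smooth functions under the second norm is the Hölder–Besov space $\mathcal C^{-\gamma}$.

Unless we say otherwise, constants do not depend on the cutoff $\varepsilon$, on $L$, or on the scale. The letter $I$ denotes an arbitrarily large integer, on which constants may depend.

## 2 Setting and Main Results

### 2.1 Subcritical Actions

Fix $0<s\le d/2$ and set $\alpha=d/2-s\ge0$. We consider
$$S(\phi)=\tfrac12\langle\phi,Q\phi\rangle+V(\phi),\qquad V(\phi)=\sum_{v\in\mathcal V}c_v\int\prod_{i=1}^{n_v}\partial^{\beta_{v,i}}\phi_{j_{v,i}}\,dx,$$
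where $\mathcal V$ is finite, $c_v\in\mathbb R$ and $n_v\ge1$. We write $a_v=\sum_i|\beta_{v,i}|$.

**Assumption 2.1.**

1. $Q(p)$ is a smooth Hermitian matrix with $Q(-p)=\overline{Q(p)}$, $Q\gtrsim\langle p\rangle^{2s}$ and $|\partial^\beta Q|\lesssim\langle p\rangle^{2s-|\beta|}$. The limit $Q_\star(p)=\lim_{\lambda\to\infty}\lambda^{-2s}Q(\lambda p)$ exists locally uniformly.
2. For every $v$ one has $\omega_v:=d-n_v\alpha-a_v>0$, and $n_v\ge3$ for some $v$.

The condition $\omega_v>0$ is the usual notion of subcriticality, or super-renormalisability. Define
$$\sigma=\min_{n_v\ge3}\frac{2s-a_v}{n_v-2},\qquad D=2\sigma+2s,\qquad \bar n=\frac D\sigma,\qquad\delta=D-d=2(\sigma-\alpha).$$
Subcriticality gives $\sigma>\alpha$, so that $\delta>0$.

The *weight* of a monomial with $n$ fields and $a$ derivatives is $n\sigma+a$. All monomials in $V$ have weight at most $D$, and those of weight $D$ have $n_v\ge3$. Let $V_\star$ be the sum of the latter, and set
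$$S_\star(h)=\tfrac12\langle h,Q_\star h\rangle+V_\star(h),\qquad c_\star=\inf_{h\ne0}\frac{S_\star(h)}{\|h\|_{L^{\bar n}}^{\bar n}},$$
where $h$ ranges over trigonometric polynomials. By scaling, $c_\star$ does not depend on $L$.

### 2.2 The BPHZ Counterterms

**Definition 2.2.** A *regulator* is a smooth even function $\varrho:\mathbb R^d\to[0,1]$ such that $\varrho(0)=1$ and $|\partial^\beta\varrho|\lesssim\langle p\rangle^{-2M-|\beta|}$ for some $M\ge2D$. It is *elliptic* if also $\varrho\gtrsim\langle p\rangle^{-2M}$.

The Pauli–Villars regulator $\langle p\rangle^{-2M}$ is elliptic. For $\varepsilon\in[0,1]$, let $\mu_\varepsilon$ be the centred Gaussian measure with covariance $\Sigma_\varepsilon=\varrho(\varepsilon p)Q(p)^{-1}$. Set
$$G_t=(\partial_t\chi_t)\,\Sigma_\varepsilon,\qquad q(\lambda)=\lambda^{2s}(1+\varepsilon\lambda)^{2M}.$$
Then $G_t$ is non-negative, is supported in $e^t\le|p|\le2e^t$, and satisfies
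$$|\partial^\beta G_t|\lesssim q(e^t)^{-1}e^{-|\beta|t}.\tag{2.1}$$

A *kernel* of order $n$ is a smooth symmetric function $U$ on $\{p\in(\mathbb R^d)^n:\sum p_i=0\}$, with values in the $n$-linear forms on $\mathbb C^{\mathfrak n}$, such that $U(-p)=\overline{U(p)}$. It acts on trigonometric polynomials by
$$U(\phi_1,\dots,\phi_n)=L^d\sum_{p}U(p)[\hat\phi_1(p_1),\dots,\hat\phi_n(p_n)],\qquad U(\phi)=U(\phi,\dots,\phi).$$
Polynomial kernels correspond to local functionals.

We expand Polchinski's equation
$$\partial_tU=-\tfrac12\operatorname{Tr}(G_t\nabla^2U)+\tfrac12\langle\nabla U,G_t\nabla U\rangle\tag{2.2}$$
according to the numbers $m\in\mathbb N^{\mathcal V}\setminus\{0\}$ of vertices and $\ell\ge0$ of loops. The kernel $U^{m,\ell}_t$ has order and degree
$$n=2-2\ell+\sum_vm_v(n_v-2),\qquad\deg(m,\ell)=d-n\alpha-\sum_vm_v\omega_v,$$
and it vanishes if $n<0$ or $\ell<0$. In infinite volume, the right-hand side of (2.2) has kernels
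$$\begin{aligned}\dot U^{m,\ell}_t(p)={}&-\binom{n+2}2\int U_t^{m,\ell-1}(p,p_0,-p_0)\cdot G_t(p_0)\,\frac{dp_0}{(2\pi)^d}\\&+\frac12\sum n'n''\operatorname{Sym}\Big[U_t^{m',\ell'}(p',p_0)\cdot G_t(p_0)\cdot U_t^{m'',\ell''}(-p_0,p'')\Big].\end{aligned}\tag{2.3}$$
Dots denote contraction of components. The sum runs over $(m',\ell')+(m'',\ell'')=(m,\ell)$, with $p=(p',p'')$ and $p_0=-\sum p_i'$.

**Definition 2.3.** For $|m|=1$ and $\ell=0$, let $U^{m,\ell}_t$ be the kernel of the corresponding monomial of $V$. Otherwise, recursively in the lexicographic order on $(|m|,\ell)$, set
$$U^{m,\ell}_t=\int_0^t\mathcal T\dot U^{m,\ell}_{t'}\,dt'-\int_t^\infty(1-\mathcal T)\dot U^{m,\ell}_{t'}\,dt'.\tag{2.4}$$
Here $\mathcal T$ takes the Taylor polynomial at $p=0$ of order $\lfloor\deg(m,\ell)\rfloor$, and $\mathcal T=0$ if the degree is negative. For $\varepsilon>0$, the renormalised interaction and measure are
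$$V_\varepsilon=V+\sum_{\ell\ge1,\ \deg(m,\ell)\ge0}\int_0^\infty\mathcal T\dot U_t^{m,\ell}\,dt,\qquad\nu_\varepsilon=e^{-V_\varepsilon}\mu_\varepsilon .$$

The integrals converge by Lemma 3.1 below. Formula (2.4) is the BPHZ prescription: superficially divergent kernels are subtracted at zero momentum and unit scale. The counterterms are local, finite in number and independent of $L$. They include a constant, and for $\Phi^4_3$ the only other one is the usual mass term.

### 2.3 Main Results

Assumption 2.1 is in force from now on.

**Theorem 2.4.** *Fix $L$ and $\gamma\in(\alpha,\sigma)$. There is a non-zero Borel measure $\nu$ on $\mathcal C^{-\gamma}$, finite on bounded sets, such that for every regulator*
$$\lim_{\varepsilon\to0}\int F\,d\nu_\varepsilon=\int F\,d\nu$$
*for all bounded continuous $F$ with bounded support. Furthermore, let $B$ be a sufficiently large centred ball, let $h$ be a trigonometric polynomial and set $h_\lambda=\lambda^\sigma h(\lambda\,\cdot)$. Then*
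$$\lim_{\mathbb N\ni\lambda\to\infty}\lambda^{-D}\log\nu(h_\lambda+B)=-S_\star(h).\tag{2.5}$$

**Theorem 2.5.** *If $c_\star<0$, then $\nu$ has infinite mass. If $c_\star>0$, then $\nu$ has finite mass and is not a multiple of a Gaussian measure. In the latter case, for every elliptic regulator there are $c,C>0$, depending on $L$ and $\gamma$, such that*
$$\sup_{0<\varepsilon\le1}\nu_\varepsilon(\|\phi\|_{-\gamma}\ge R)\le C\exp(-R^c),\qquad R\ge0.\tag{2.6}$$
*In particular $\nu_\varepsilon\to\nu$ weakly, and the partition functions and all Schwinger functions converge.*

**Theorem 2.6.** *Let $c_\star>0$, let the regulator be elliptic and let $L$ range over powers of $2$. Write $Z_{\varepsilon,L}$ for the mass of $\nu_\varepsilon$.*

1. *One has $|\log Z_{\varepsilon,L}|\le CL^d$ uniformly in $\varepsilon\in(0,1]$ and $L$, and $L^{-d}\log Z_{\varepsilon,L}$ converges as $(\varepsilon,L)\to(0,\infty)$.*
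2. *The measures $\nu_\varepsilon/Z_{\varepsilon,L}$ form a tight family on $\mathcal S'(\mathbb R^d)$, and all moments of $\phi(f)$ are uniformly bounded for every Schwartz function $f$.*

**Remark 2.7.** Here are three families of examples.

1. Let $Q=\langle p\rangle^{2s}$ and $V=\int P(\phi)$, where $P$ is a subcritical polynomial of degree at least $4$ whose leading form is positive away from $0$. Then $c_\star>0$. This includes $\Phi^4$ for all $d/4<s\le d/2$, such as the bi-Laplacian model in dimensions $4$ to $7$.
2. Let $d=\mathfrak n=3$, $Q=\langle p\rangle^2$ and $V=\int g|\phi|^2\operatorname{div}\phi+\lambda|\phi|^4$. Rescaling the field gives $c_\star=\lambda-c_0g^2$ for some $c_0\in(0,\frac12]$. The measure is therefore normalisable for $\lambda>c_0g^2$ and is not for $\lambda<c_0g^2$.
3. For $\Phi^3_5$, and for $\Phi^4_3$ with negative coupling, one has $c_\star<0$.

We make no claim about the total mass when $c_\star=0$.

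## 3 The Effective Potential

On $\mathbb T_L$, the integral in (2.3) is replaced by $L^{-d}\sum_{p_0\in(2\pi/L)\mathbb Z^d}$, and the other momenta remain continuous variables. Denote the resulting expression by $\dot U^L$, and the kernels of Definition 2.3 by $U^\infty$. Suppressing $(m,\ell)$, we define recursively
$$U_t^L=U_t^\infty-\int_t^\infty(\dot U_{t'}^L-\dot U_{t'}^\infty)\,dt',$$
so that $\partial_tU^L=\dot U^L$. We write $f_t=\mathcal O(a_t)$ if, for every $\beta$, one has $|\partial^\beta f_t|\lesssim a_te^{-|\beta|t}$ on $\Omega_t=\{\max_i|p_i|\le4e^t\}$.

**Lemma 3.1.** *The following hold for $\varepsilon\in[0,1]$ and $L\in[1,\infty]$, with $\deg=\deg(m,\ell)$.*

1. *$U^L_t=\mathcal O((1+t)^Ce^{t\deg})$, and $\dot U^L_t$ satisfies the same bound with an additional factor $(1+\varepsilon e^t)^{-2M}$.*
2. *$U^L_t-U^\infty_t=\mathcal O((Le^t)^{-I})$.*
3. *If $\ell=0$ and $|m|\ge2$, then $U^L_t(p)=0$ whenever $\sum|p_i|<e^t$.*
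4. *As $\varepsilon\to0$, the kernels and their derivatives in $p$ converge locally uniformly to those for $\varepsilon=0$, which do not depend on $\varrho$.*

*Proof.* We argue by induction, starting with $L=\infty$. The kernel of a vertex is a homogeneous polynomial of degree $a_v=\deg$. For the induction step, note that
$$\deg(m,\ell-1)+d-2s=\deg(m',\ell')+\deg(m'',\ell'')-2s=\deg(m,\ell).$$
The bound on $\dot U$ therefore follows from (2.1) and (2.3).

The coefficient of $p^\beta$ in the first term of (2.4) is bounded by a multiple of $(1+t)^{C+1}e^{t(\deg-|\beta|)}$, since $|\beta|\le\deg$. For the second term, let $r$ be the smallest integer such that $r>\deg$ and $r\ge|\beta|$. For $p\in\Omega_t$ and $t'\ge t$, Taylor's formula gives
$$|\partial^\beta(1-\mathcal T)\dot U_{t'}(p)|\lesssim(1+t')^Ce^{t'(\deg-r)}e^{t(r-|\beta|)}.$$
This is integrable in $t'$, which proves the first claim.

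For finite $L$, the difference $\dot U^L-\dot U^\infty$ consists of terms containing an earlier difference $U^L-U^\infty$, together with the error in a Riemann sum. The summand is smooth and compactly supported at scale $e^t$, so Poisson summation bounds this error by $\mathcal O((Le^t)^{-I})$. This proves the second claim, and with it the first for finite $L$.

If $\ell=0$, only the second line of (2.3) is present. It vanishes for $\sum|p_i|<e^t$ by the support property of $G_t$. Hence $\mathcal T\dot U=0$, and the third claim follows. The last claim follows by induction and dominated convergence. ∎

Since $\deg<d<2M$, the counterterms are finite for $\varepsilon>0$. We drop the superscript $L$ from now on.

We now fix $\gamma\in(\alpha,\sigma)$, $K\ge1$ and $\mathfrak b\in(0,1]$. The last parameter only matters when $L$ varies. The numbers $\eta_v=2s-a_v-(n_v-2)\gamma$ are positive, and the definitions give
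$$\deg(m,\ell)+n\gamma=2\gamma+2s-2\ell(\gamma-\alpha)-\sum_vm_v\eta_v.\tag{3.1}$$
The same identity with $\gamma=\sigma$ shows that *every counterterm has weight at most $d$*.

Fix $0<\eta<\min(\gamma,\min_v\eta_v)$ and an integer $N$ with $N\eta\ge D+1+d/\mathfrak b$. By (3.1), all counterterms have $|m|\le N$. Define
$$U_t=\sum_{|m|\le N,\ \ell\ge0}U^{m,\ell}_t,\qquad b_t=G_t\nabla U_t .$$
Then $U_t$ is a polynomial, of degree at most $n_0$ say, and
$$\partial_tU_t+\tfrac12\operatorname{Tr}(G_t\nabla^2U_t)=\tfrac12\langle\nabla U_t,G_t\nabla U_t\rangle-R_t.\tag{3.2}$$
Here $R_t$ collects the terms of $\frac12\langle\nabla U_t,G_t\nabla U_t\rangle$ with $|m'|+|m''|>N$. We also fix an integer $J$ with $e^J>2n_0$.

**Lemma 3.2.** *Let $\phi,\psi,f,g\in E_t$ with $\|\phi\|_t,\|\psi\|_t\le2K$. Then*
$$|\langle\nabla U_t(\phi),f\rangle|\lesssim e^{(\gamma+2s-\eta)t}\|f\|_{L^1},\qquad|\nabla^2U_t(\phi)[f,g]|\lesssim e^{(2s-\eta)t}\|f\|_{L^1}\|g\|_\infty,\tag{3.3}$$
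$$\|b_t(\phi)\|_t\lesssim e^{-\eta t},\qquad\|b_t(\phi)-b_t(\psi)\|_\infty\lesssim e^{-\eta t}\|\phi-\psi\|_\infty,\qquad|R_t(\phi)|\lesssim L^de^{(D-N\eta)t}.\tag{3.4}$$
*If moreover $\phi,\psi\in E_{t-J}$, then $b_t(\phi)=0$ and*
$$|(U_t-V)(\phi)|\lesssim L^de^{dt},\qquad|(U_t-V)(\phi)-(U_t-V)(\psi)|\lesssim e^{(d-\gamma)t}\|\phi-\psi\|_{L^1}.\tag{3.5}$$

*Proof.* Kernels of order $0$ contribute a constant of size $O(L^de^{dt})$. For $n\ge1$, multiply $U^{m,\ell}_t$ by $\prod_i\chi(e^{-t}p_i/2)$, which does not change its action on $E_t$, and take the Fourier transform in $p_2,\dots,p_n$. This gives
$$U_t^{m,\ell}(\phi_1,\dots,\phi_n)=\int_{\mathbb T_L}\int_{\mathbb R^{d(n-1)}}\mathsf U(y)[\phi_1(x),\phi_2(x+y_2),\dots,\phi_n(x+y_n)]\,dy\,dx,\tag{3.6}$$
where $\int|\mathsf U(y)|\langle e^ty\rangle^Idy\lesssim(1+t)^Ce^{t\deg}$ by Lemma 3.1. By (3.1) it follows that
$$|U_t^{m,\ell}(\phi_1,\dots,\phi_n)|\lesssim e^{(\gamma+2s-2\ell(\gamma-\alpha)-|m|\eta)t}\|\phi_1\|_{L^1}\prod_{i\ge2}\|\phi_i\|_t.\tag{3.7}$$
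This implies (3.3). By (2.1), $G_t$ maps $L^1$ into $E_t$, and its norm on $L^1$ is $O(e^{-2st})$. The bounds (3.4) now follow from (3.7) by duality.

For $\phi\in E_{t-J}$, the frequencies of $\nabla U_t(\phi)$ are smaller than $e^t$, so $b_t(\phi)=0$. By Lemma 3.1(3), only terms with $\ell\ge1$ contribute to $(U_t-V)(\phi)$. For these the exponent in (3.7) is at most $(d-\gamma)t$, which gives (3.5). ∎

Finally, for $\varepsilon>0$ one has $U_t-V_\varepsilon=-\int_t^\infty\partial_{t'}U_{t'}\,dt'$. The same argument and Lemma 3.1(1) then give
$$|U_t(\phi)-V_\varepsilon(\phi)|\le C_{\varepsilon,L}\,e^{(d-2M)t}(1+\|\phi\|_\infty)^{n_0},\qquad\phi\in E_t.\tag{3.8}$$

## 4 Small Fields

### 4.1 A Representation of the Measure

Under $\mathbf P$, let $(X_t)_{t\ge0}$ be the continuous centred Gaussian process with independent increments such that $X_t$ has covariance $\chi_t\Sigma_\varepsilon$. We write $\mu^t$ for the law of $X_t$. All paths that we consider have the property
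$$X_t\in E_t,\qquad X_{t'}-X_t\text{ has only frequencies }|p|\ge e^t\text{ for }t'\ge t.\tag{4.1}$$
The limit $X_\infty$ is determined by $\chi_tX_\infty=\chi_tX_{t'}$ for $t'\ge t+1$, and under $\mathbf P$ it has law $\mu_\varepsilon$.

For use in Section 7, we allow a perturbation
$$\Phi(\phi)=\int F_0(\chi_{i}\phi(x))\,dx,\tag{4.2}$$
where $i\in\mathbb N$ and $F_0:\mathbb R^{\mathfrak n}\to[0,1]$ is $1$-Lipschitz. Until then the reader may take $\Phi=0$.

Fix $\kappa\in(0,\gamma-\alpha)$. We call an integer $k$ *admissible* if $k>i$ and $k\ge k_0+\mathfrak b\log L$. The constant $k_0$ is large and does not depend on $\varepsilon$, $L$ or $\Phi$. Set
$$w_j=e^{(d/2+\kappa)j}q(e^j)^{-1/2}\le e^{(\alpha+\kappa)j},$$
$$\mathcal N_k(X)=\Big\{\sup_{j\le t\le j+1}\|X_t-X_j\|_\infty\le w_j\text{ for all integers }j\ge k\Big\}.$$

**Lemma 4.1.** *For admissible $k$, the events $\mathcal N_{k-1}(X)$ and $\{\|X_k\|_k\le\frac14\}$ both have $\mathbf P$-probability at least $1-\exp(-e^{\kappa k})$.*

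*Proof.* By Bernstein's inequality, the supremum norm on $E_{j+1}$ is comparable to the maximum over a grid of $O(L^de^{dj})$ points. At each point, $X_t-X_j$ is a Gaussian martingale on $[j,j+1]$ with variance $O(e^{dj}/q(e^j))$. The $j$th condition therefore fails with probability at most $CL^de^{dj}\exp(-ce^{2\kappa j})$. We sum over $j$ and use $L^d\le e^{dk/\mathfrak b}$. The second event is treated in the same way, since $X_k(x)$ has variance $O(ke^{2\alpha k})$. ∎

Let $\bar b_t$ be the composition of $b_t$ with the radial retraction onto $\{\|\phi\|_t\le2K\}$. Let $\mathbf P_k$ be the law of the solution to
$$X_t=W_t-\int_k^{t\vee k}\bar b_{t'}(X_{t'})\,dt',\tag{4.3}$$
where $W$ has law $\mathbf P$. On bounded time intervals this is a finite-dimensional equation with Lipschitz drift. We also use (4.3) to regard $W$ as a function of $X$.

For $\varepsilon>0$ we introduce the measures
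$$\boldsymbol\nu=e^{(\Phi-V_\varepsilon)(X_\infty)}\mathbf P,\qquad\boldsymbol\pi_k=\mathbf 1_{\|X_k\|_k\le K}\,e^{(\Phi-U_k)(X_k)}\mathbf P_k,$$
and we write $z_k$ for the mass of $\boldsymbol\pi_k$. We will use the sets
$$\begin{aligned}\mathcal S_k&=\{\|X_k\|_k\le K\}\cap\{\textstyle\sup_{t\ge k}\|X_t\|_t\le2K\},\\ \mathcal G_k&=\{\|X_k\|_k\le K\}\cap\mathcal N_k(W),\\ \mathcal A_k&=\{\phi:\textstyle\sup_{t\ge k}\|\chi_t\phi\|_t\le K/4\}.\end{aligned}$$

**Proposition 4.2.** *Let $\varepsilon>0$ and let $k$ be admissible.*

1. *On $\mathcal S_k$ one has $d\boldsymbol\nu/d\boldsymbol\pi_k=1+O(e^{-k})$.*
2. *On $\mathcal G_k$ one has $\|X_t\|_t\le Ke^{-\gamma(t-k)}+O(e^{-ck})$ for $t\ge k$, so that $\mathcal G_k\subset\mathcal S_j$ for all integers $j\ge k$. Furthermore,*
$$\boldsymbol\nu(\mathcal G_k)\asymp\boldsymbol\nu(\mathcal S_k)\asymp z_k,\qquad\boldsymbol\nu(\mathcal S_k\setminus\mathcal G_k)\lesssim\exp(-e^{\kappa k})\,z_k .$$
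3. *There is an event $\mathcal I_k$, independent of $X_\infty$ under $\mathbf P$ and of probability at least $1-e^{-k}$, on which $\|X_t-\chi_tX_\infty\|_\infty\lesssim e^{(\alpha+\kappa)t}$ for all $t\ge k$. In particular, $\sup_{t\ge k}\|X_t\|_t\le K/2$ on $\mathcal I_k\cap\{X_\infty\in\mathcal A_k\}$.*

*Proof.* The Cameron–Martin energy of the drift in (4.3) is at most $C_{\varepsilon,L}\int_k^\infty e^{(D-2M)t}dt<\infty$, so Girsanov's theorem applies on the whole half-line. On $\mathcal S_k$ the retraction is inactive, and
$$-\log\frac{d\mathbf P_k}{d\mathbf P}=\int_k^\infty\langle\nabla U_t(X_t),dX_t\rangle+\frac12\int_k^\infty\langle\nabla U_t,G_t\nabla U_t\rangle(X_t)\,dt .$$
By Itô's formula and (3.2), the right-hand side equals
$$\lim_{T\to\infty}U_T(X_T)-U_k(X_k)+\int_k^\infty R_t(X_t)\,dt .$$
Lemma 4.1 and Bernstein's inequality show that $X_T\to X_\infty$ in $C^d$ almost surely, since $\varepsilon>0$ and $M\ge2D$. By (3.8), the limit is therefore $V_\varepsilon(X_\infty)$. The last integral is $O(e^{-k})$ by (3.4) and the choice of $N$. Since $\Phi(X_\infty)=\Phi(X_k)$, the first claim follows.

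On $\mathcal G_k$, (4.3) and (3.4) give
$$\|X_t\|_\infty\le Ke^{\gamma k}+Ce^{(\gamma-\eta)t}+Ce^{(\alpha+\kappa)t}.$$
Under $\mathbf P_k$ the event $\mathcal N_k(W)$ is independent of $X_k$. The second claim now follows from the first and Lemma 4.1.

For the third, the Gaussian process $X_t-\chi_tX_\infty$ is uncorrelated with $X_\infty$, and hence independent of it. It equals $(X_t-X_{t-1})-\chi_t(X_{t+1}-X_{t-1})$, so it satisfies the stated bound on $\mathcal N_{k-1}(X)$. We let $\mathcal I_k$ be the event that this bound holds. ∎

The next lemma says that a field which is small at scale $k$ only has fluctuations of Gaussian size beyond a bounded number of further scales.

**Lemma 4.3.** *There is an integer $J_1\ge1$ such that, on $\mathcal G_k$,*
$$a_j:=\sup_{j\le t\le j+1}\|X_t-X_j\|_\infty\lesssim w_j\qquad\text{for all }j\ge k+J_1 .$$

*Proof.* For $j\ge k+J$ and $t\in[j,j+1]$, Lemma 3.2 gives $b_t(X_{j-J})=0$. By (3.4) and (4.3),
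$$a_j\le w_j+Ce^{-\eta j}(a_{j-J}+\dots+a_j).$$
We also have $a_j\lesssim e^{\gamma j}$ for $j\ge k$, and $w_{j'}\asymp w_j$ for $|j-j'|\le J$. By induction on $r$, it follows that $a_j\le C_r(w_j+e^{(\gamma-r\eta)j})$ for $j\ge k+rJ$. Since $w_j\gtrsim e^{-Mj}$, it suffices to take $r\eta\ge\gamma+M$. ∎

### 4.2 Convergence on Bounded Sets

*Proof of Theorem 2.4.* Here $\Phi=0$, and constants may depend on $L$.

Let $F\ge0$ be bounded and measurable, and suppose that it vanishes outside $\{\|\phi\|_{-\gamma}\le K/4\}$. Let $\Theta_k\in[0,1]$ be a continuous function of $\sup_{t\ge k}\|X_t\|_t$ that equals $1$ below $K/2$ and $0$ above $K$. Parts 1 and 3 of Proposition 4.2 give, uniformly in $\varepsilon$,
$$\int F\,d\nu_\varepsilon=(1+O(e^{-k}))\int e^{-U_k(X_k)}\,\Theta_k\,F(X_\infty)\,d\mathbf P_k.\tag{4.4}$$

Let $\mathcal X$ be the separable Banach space of continuous paths that satisfy (4.1) and $\|X_t\|_t\to0$, with norm $\sup_t\|X_t\|_t$. The map $X\mapsto X_\infty$ is continuous from $\mathcal X$ to $\mathcal C^{-\gamma}$.

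For fixed $k$, the laws $\mathbf P_k$ converge weakly on $\mathcal X$ as $\varepsilon\to0$, to the law for $\varepsilon=0$. On bounded time intervals this follows from Lemma 3.1(4) and continuous dependence for (4.3). For the tail,
$$\sup_{t\ge T}\|X_t\|_t\le\sup_{t\ge T}\|W_t\|_t+Ce^{-\eta T},$$
which tends to $0$ in probability as $T\to\infty$, uniformly in $\varepsilon$, by Lemma 4.1.

If $F$ is continuous, the integral on the right of (4.4) therefore converges to a finite limit that does not depend on $\varrho$. Since $k$ is arbitrarily large, the same is true of the left-hand side. Using (4.4) for one fixed $k$ also shows that the restrictions of $\nu_\varepsilon$ to any ball are tight as $\varepsilon\to0$. The limit is thus given by a measure $\nu$ that is finite on bounded sets.

It remains to prove (2.5), which for $h=0$ also shows that $\nu\ne0$. Write $\gamma_0$ for the exponent in the statement and $B_R$ for the ball of radius $R$ in $\mathcal C^{-\gamma_0}$. We apply the results above with $K=1$, with $\kappa<\gamma_0-\alpha$, and with $\gamma\in(\gamma_0,\sigma)$ so close to $\sigma$ that
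$$(\gamma+2s+\gamma_0)\,\sigma/\gamma<D .$$
Let $k$ be the smallest integer with $e^{\gamma k}\ge8(1+\|h\|_\infty)\lambda^\sigma$. For large $\lambda$ one has $h_\lambda\in E_{k-J}$.

Let $\mathcal W\subset E_k$ be a set on which $\|w\|_\infty\lesssim e^{\gamma_0k}$, and suppose that $\mu^k(\mathcal W)\ge\frac12$. For $\varepsilon$ small enough, depending on $\lambda$, the Cameron–Martin formula gives
$$\begin{aligned}\int_{h_\lambda+\mathcal W}e^{-U_k}d\mu^k&=\int_{\mathcal W}\exp\Big(-U_k(h_\lambda+w)-\langle\Sigma_\varepsilon^{-1}h_\lambda,w+\tfrac12h_\lambda\rangle\Big)\mu^k(dw)\\&=\exp\big(-S(h_\lambda)+O(e^{(\gamma+2s+\gamma_0)k})\big)=\exp\big(-\lambda^DS_\star(h)+o(\lambda^D)\big).\end{aligned}\tag{4.5}$$
In the second step we used (3.3), (3.5) and $d<\gamma+2s+\gamma_0$.

For the upper bound, note that $h_\lambda+B_R\subset\mathcal A_k$ for large $\lambda$. On $\mathcal I_k\cap\{X_\infty\in h_\lambda+B_R\}$ one has $\|X_k-h_\lambda\|_\infty\lesssim e^{\gamma_0k}$. Proposition 4.2 therefore bounds $\nu_\varepsilon(h_\lambda+B_R)$ by a multiple of (4.5).

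For the lower bound, take $\mathcal W=E_k\cap B_{R_1}$. By Lemma 4.1, $\mu^k(\mathcal W)\ge\frac12$ for some $R_1$ that does not depend on $k$. Since $b_t(h_\lambda)=0$ for $t\ge k$, on $\mathcal G_k\cap\{X_k\in h_\lambda+\mathcal W\}$ we have
$$\|X_t-h_\lambda\|_\infty\le Ce^{\gamma_0t}+C\int_k^te^{-\eta t'}\|X_{t'}-h_\lambda\|_\infty\,dt'.$$
Gronwall's lemma shows that $X_\infty\in h_\lambda+B_{R_0}$ on this event, with $R_0$ independent of $h$ and $\lambda$. Hence $\nu_\varepsilon(h_\lambda+B_{R_0})$ is at least a multiple of (4.5). Letting $\varepsilon\to0$ gives (2.5) for every ball of radius greater than $R_0$. ∎

## 5 Localising the Classical Action

For the rest of the article, $c_\star>0$ and the regulator is elliptic. Set
$$Q_\varepsilon=\Sigma_\varepsilon^{-1},\qquad S_\varepsilon(f)=\tfrac12\langle f,Q_\varepsilon f\rangle+V(f),\qquad\mathcal E_\varepsilon(f)=\langle f,Q_\varepsilon f\rangle+\|f\|^{\bar n}_{L^{\bar n}}.$$
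Note that $S_\varepsilon$ contains no counterterms, and that $Q\le Q_\varepsilon\asymp q(\langle p\rangle)$.

**Lemma 5.1.** *For smooth $f$ and $\varepsilon\in[0,1]$,*
$$c\,\mathcal E_\varepsilon(f)-C\le S_\varepsilon(f)\le C(\mathcal E_\varepsilon(f)+1).$$
*The constants may depend on $L$, but they do not if $f$ is supported in a ball of radius $\frac14$.*

*Proof.* The upper bound follows from Lemma A.1. Every monomial in $V_\star$ has fewer than $2s$ derivatives, so the same lemma and Young's inequality give
$$S_\star(f)\ge c\|f\|_{H^s}^2-C\|f\|_{L^{\bar n}}^{\bar n}-C.$$
A convex combination of this bound and $S_\star(f)\ge c_\star\|f\|^{\bar n}_{L^{\bar n}}$ yields $S_\star\ge c\,\mathcal E_0-C$.

By Lemma A.1 and the definition of $Q_\star$, the difference $|S-S_\star|$ is bounded by an arbitrarily small multiple of $\mathcal E_0$ plus a constant. This proves the lower bound for $\varepsilon=0$. Adding $\frac12\langle f,(Q_\varepsilon-Q)f\rangle\ge0$ proves it in general.

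If $f$ is supported in a ball of radius $\frac14$, we may regard it as a function on $\mathbb T_1$. By (A.1), this changes $\langle f,Q_\varepsilon f\rangle$ by $O(\|f\|_{L^1}^2)$, which can be absorbed since $\bar n>2$. ∎

Fix a smooth function $\psi$ with $\mathbf 1_{B(0,1)}\le\psi\le\mathbf 1_{B(0,2)}$, and write $\psi_x^r=\psi((\cdot-x)/r)$. The next lemma shows that deleting a function from the ball where its energy is largest lowers its action.

**Lemma 5.2.** *There is a finite set of smooth functions $\theta:\mathbb R^d\to[0,1]$, supported in $B(0,4)$, with the following property. Given $r\le\frac1{20}$ and a smooth function $u$, set*
$$E=\max_x\mathcal E_\varepsilon(\psi^r_xu),\qquad Y=1+q(1/r)\,(r^d/E)^{2s/D}E .$$
*Then there are $\theta$ in this set and a point $x$ such that $g=\theta^r_xu$ satisfies*
$$S_\varepsilon(u)-S_\varepsilon(u-g)\ge cE-CY,\qquad\mathcal E_\varepsilon(g)\le C(E+Y).$$

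*Proof.* Since $1-2/\bar n=2s/D$, Hölder's inequality gives $q(1/r)\|u\|^2_{L^2(B(y,r))}\lesssim Y$ for every $y$. All error terms from Lemma A.2 will therefore be $O(Y)$.

Let $x$ attain the maximum. A partition of unity writes $\psi_x^{4r}$ as a sum of boundedly many smooth multiples of functions $\psi^r_y$. Lemma A.2(1) then gives
$$\mathcal E_\varepsilon(\psi^{4r}_xu)\le C(E+Y).\tag{5.1}$$

Choose $I$ disjoint concentric annuli in $B(x,4r)\setminus B(x,3r)$. Let $\theta_j$ be a cutoff that passes from $1$ to $0$ in the interior of the $j$th annulus. Let $\zeta_j\in[0,1]$ be supported in that annulus and equal to $1$ on a neighbourhood of $\operatorname{supp}\nabla\theta_j$. We take all these functions to be rescaled translates of fixed ones. In the rest of this proof, only the constants $C_I$ depend on $I$.

Set $f_j=\theta_ju$ and $g_j=(1-\theta_j)u$. With $\mathcal D(f,g)=S_\varepsilon(f+g)-S_\varepsilon(f)-S_\varepsilon(g)$, we have
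$$S_\varepsilon(u)-S_\varepsilon(u-f_j)=S_\varepsilon(f_j)+\mathcal D(f_j,g_j).$$
Since $\psi^r_xu=\psi_x^rf_j$, Lemmas A.2(1) and 5.1 give $S_\varepsilon(f_j)\ge cE-CY$.

The contribution of $V$ to $\mathcal D(f_j,g_j)$ is an integral over $\operatorname{supp}f_j\cap\operatorname{supp}g_j$, near which $\zeta_j=1$. Hence
$$\mathcal D(f_j,g_j)-\mathcal D(\zeta_jf_j,\zeta_jg_j)=\langle(1-\zeta_j)f_j,Q_\varepsilon g_j\rangle+\langle\zeta_jf_j,Q_\varepsilon(1-\zeta_j)g_j\rangle .$$
In both terms on the right the supports are separated, so Lemma A.2(2) bounds them by $C_IY$. By Lemma 5.1,
$$\sum_j|\mathcal D(f_j,g_j)|\le C\sum_j\big(\mathcal E_\varepsilon(\zeta_jf_j)+\mathcal E_\varepsilon(\zeta_jg_j)\big)+C_IY\le CE+C_IY.$$
The last step uses (5.1) and Lemma A.2(1) for the functions $\zeta_j\theta_j$ and $\zeta_j(1-\theta_j)$, whose sum is at most $1$.

Some $j$ therefore satisfies $|\mathcal D(f_j,g_j)|\le CE/I+C_IY$. We fix $I$ so that $C/I\le c/2$ and take $g=f_j$. The bound on $\mathcal E_\varepsilon(g)$ follows from (5.1) and Lemma A.2(1). ∎

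## 6 Large Fields

From now on we take $K=1$. We choose $\tau>0$, then $\gamma<\sigma$, then $\kappa>0$, such that
$$\tau<\frac s{s+M},\qquad D\tau\le\frac\delta4,\qquad\bar n(\sigma-\gamma)<\tau\delta,\qquad\kappa\le\frac\delta{8d}.\tag{6.1}$$
These conditions imply that $\alpha+\kappa<\gamma$. Let $Z$ be the mass of $\boldsymbol\nu$.

**Proposition 6.1.** *For $\varepsilon>0$ one has $Z<\infty$. Furthermore, for every admissible $k$,*
$$\boldsymbol\nu(X_\infty\notin\mathcal A_k)\le\exp(-e^{\kappa k})\,Z,\qquad Z\asymp z_k .$$

*Proof.* For finiteness, we allow constants to depend on $\varepsilon$ and $L$. The counterterms have weight at most $d<D$, so Lemmas A.1 and 5.1 give
$$V_\varepsilon(\phi)\ge c\|\phi\|^{\bar n}_{L^{\bar n}}-C\|\phi\|^2_{H^s}-C.$$
By interpolation, this is at least $-a\|\phi\|^2_{H^{s+1}}-C_a$ for every $a>0$. Fernique's theorem then gives $Z<\infty$.

The sets $\mathcal A_k$ increase, and their union contains all bounded functions. It therefore suffices to show that
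$$\boldsymbol\nu(X_\infty\in\mathcal A_k\setminus\mathcal A_{k-1})\lesssim\exp(-e^{\kappa k})\,Z.\tag{6.2}$$
Summing (6.2) over scales greater than $k$ gives the first bound, and the second then follows from Proposition 4.2.

Set $\Lambda=e^k$, and call a quantity *negligible* if it is $O(\Lambda^{-I})$ for as large an $I$ as we wish. Note that $L$ and $q(\Lambda)$ are bounded by fixed powers of $\Lambda$.

*Step 1: Reduction to the effective measure.* Let $t=k+J_2$, where the integer $J_2\ge J_1+J+1$ is fixed in Step 3. On the event $\mathcal G_k\cap\{X_\infty\in\mathcal A_k\setminus\mathcal A_{k-1}\}$, write $X_t=u+w$ with $u=X_{k+J_1}$. Then
$$\begin{gathered}u\in E_{k+J_1},\qquad c\Lambda^\gamma\le\|u\|_\infty\le A:=2e^{\gamma(k+J_1)},\\ w\in E_t\text{ has only frequencies }|p|\ge\Lambda,\qquad\|w\|_\infty\le Cw_k.\end{gathered}\tag{6.3}$$
The lower bound holds because $\|\chi_{t'}u\|_{t'}=\|\chi_{t'}X_\infty\|_{t'}>\frac14$ for some $t'\in[k-1,k]$. The bound on $w$ is Lemma 4.3.

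Let $\mathcal B\subset E_t$ be the compact set of all sums $u+w$ that satisfy (6.3), and set $\tilde U=U_t-\Phi$. By Proposition 4.2, used at scales $k$ and $t$, the left-hand side of (6.2) is at most
$$C\exp(-e^{\kappa k})\,Z+C\int_{\mathcal B}e^{-\tilde U}d\mu^t.\tag{6.4}$$

*Step 2: The classical gain.* Define $\lambda$ by $q(\lambda)=\Lambda^{2s}$, so that $\Lambda^{s/(s+M)}\lesssim\lambda\le\Lambda$. Set
$$r=\Lambda^\tau/\lambda,\qquad\mathsf v=(r\Lambda)^d .$$
Then $r\le\frac1{20}$ and $r\Lambda\ge\Lambda^\tau$. Multiplying $u$ by a fixed cutoff at scale $r$ therefore gives a function on which $1-\chi_{k+J_1+1}$ is negligible, together with all derivatives.

We apply Lemma 5.2 to $u$, and first bound $E$ from below. Let $x$ be a maximum point of $|u|$. Decompose $\psi_x^ru$ into frequencies below $\lambda$ and shells above $\lambda$. Bernstein's inequality gives
$$\Lambda^\gamma\lesssim(\lambda^dE)^{1/\bar n}+\sum_{\lambda\lesssim e^j\lesssim\Lambda}\Big(\frac{e^{dj}E}{q(e^j)}\Big)^{1/2}\lesssim(\lambda^dE)^{1/\bar n}+\Lambda^{-s}(\lambda^dE)^{1/2}.$$
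For the second inequality there are two cases. If $\varepsilon\lambda\le1$, then $\lambda\asymp\Lambda$ and the sum has boundedly many terms. If $\varepsilon\lambda>1$, its terms decay geometrically because $2M>d$.

Since $\bar n\gamma<2\gamma+2s$, we conclude that $E\gtrsim\lambda^{-d}\Lambda^{\bar n\gamma}=r^d\Lambda^{\bar n\gamma-d\tau}$. By (6.1), $\bar n\gamma-d\tau>D(1-\tau)$. We also have $q(1/r)\le\Lambda^{2s(1-\tau)}$. It follows that $Y=o(E)$ as $k\to\infty$. The function $g$ given by Lemma 5.2 thus satisfies
$$S_\varepsilon(u)-S_\varepsilon(u-g)\gtrsim E,\qquad\mathcal E_\varepsilon(g)\lesssim E,\qquad E\gtrsim\mathsf v\Lambda^{3\delta/4}.\tag{6.5}$$

*Step 3: A deterministic net.* The function $g$ belongs to the class of functions that are supported in a ball of radius $4r$ and satisfy $\|g\|_\infty\le A$ and $\|\partial^\beta g\|_\infty\le C_\beta\Lambda^{\gamma+|\beta|}$.

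Up to an error $\Lambda^{-I}$, such a function is determined by the approximate position of the ball and by rounded Taylor coefficients of bounded order on a grid of mesh $\Lambda^{-1-\kappa}$. The class therefore contains a $\Lambda^{-I}$-net for the supremum norm whose cardinality has logarithm at most $C\mathsf v\Lambda^{d\kappa}\log\Lambda$.

Let $\mathcal H\subset E_{k+J_1+1}$ be the image of this net under $\chi_{k+J_1+1}$. For each $g$ there is then $h\in\mathcal H$ such that $h-g$ is negligible, together with any fixed number of derivatives. Every $h\in\mathcal H$ satisfies
$$\|h\|_\infty\le C_0A,\qquad\|h\|_{L^1}\lesssim r^d\Lambda^\gamma,$$
where $C_0$ depends only on $\chi$. We now fix $J_2$ so that $(C_0+2)A\le e^{\gamma t}$. Since $\|w\|_\infty\le A$ for large $k$, this ensures that $\|\phi\|_t\le1$ and $\|\phi-h\|_t\le1$ for all $\phi\in\mathcal B$.

*Step 4: The gain in the effective action.* The covariance of $\mu^t$ equals $Q_\varepsilon^{-1}$ on the frequencies of $h$. The density of $e^{-\tilde U}\mu^t$ at $\phi$ is therefore $e^{-\Gamma_h(\phi)}$ times its density at $\phi-h$, where
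$$\Gamma_h(\phi)=\langle h,Q_\varepsilon\phi\rangle-\tfrac12\langle h,Q_\varepsilon h\rangle+\tilde U(\phi)-\tilde U(\phi-h).$$
For $\phi=u+w$ and $h$ as in Step 3, we have $\Gamma_h(\phi)=S_\varepsilon(u)-S_\varepsilon(u-h)+T_1+T_2+T_3+T_4$, with
$$\begin{aligned}T_1&=(U_t-V)(u)-(U_t-V)(u-h),\\T_2&=U_t(u+w)-U_t(u+w-h)-U_t(u)+U_t(u-h),\\T_3&=\Phi(\phi-h)-\Phi(\phi),\\T_4&=\langle h,Q_\varepsilon w\rangle .\end{aligned}$$
Both $u$ and $u-h$ lie in $E_{t-J}$, so (3.5) gives $|T_1|\lesssim\mathsf v$. By (3.3),
$$|T_2|\lesssim\Lambda^{2s}\|h\|_{L^1}w_k\lesssim\mathsf v\Lambda^{\gamma-\alpha+\kappa}\le\mathsf v\Lambda^{\delta/2+\kappa}.$$
Since $F_0$ is $1$-Lipschitz, $|T_3|\lesssim\|h\|_{L^1}\lesssim\mathsf v\Lambda^{\delta/2}$.

In $S_\varepsilon(u-h)$ and $T_4$ we may replace $h$ by $g$, at a negligible cost. By the frequency support of $w$, we may further replace $g$ by $(1-\chi_{k-1})g$ in $T_4$. This function is negligible outside a ball of radius $5r$, and by (6.5) its $L^2$ norm is $O(q(\Lambda)^{-1/2}E^{1/2})$. Since $\|Q_\varepsilon w\|_\infty\lesssim q(\Lambda)w_k$, we obtain
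$$|T_4|\lesssim r^{d/2}q(\Lambda)^{1/2}w_kE^{1/2}=\Lambda^\kappa(\mathsf vE)^{1/2}.$$
By (6.1) and (6.5), all four terms are $o(E)$. Hence $\Gamma_h(\phi)\ge\mathsf v\Lambda^{\delta/2}$.

*Step 5: Conclusion.* We have shown that $\mathcal B$ is covered by the sets $\mathcal B_h=\mathcal B\cap\{\Gamma_h\ge\mathsf v\Lambda^{\delta/2}\}$ with $h\in\mathcal H$. Each set $\mathcal B_h-h$ is contained in $\{\|\phi\|_t\le1\}$. Changing variables in each $\mathcal B_h$, we find that
$$\int_{\mathcal B}e^{-\tilde U}d\mu^t\le|\mathcal H|\exp(-\mathsf v\Lambda^{\delta/2})\,z_t\lesssim\exp(-\tfrac12\Lambda^{\delta/2})\,Z .$$
Here we used $d\kappa\le\delta/8$, as well as $z_t\lesssim Z$ from Proposition 4.2(2). Together with (6.4), this proves (6.2). ∎

*Proof of Theorem 2.5.* If $c_\star<0$, then (2.5) with $S_\star(h)<0$ shows that $\nu$ has infinite mass.

Let $c_\star>0$ and $\Phi=0$. Since $\nu$ does not depend on the regulator, we may take it to be elliptic. For fixed $L$, Proposition 6.1 at one fixed scale bounds $Z$ uniformly in $\varepsilon$.

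Write $\gamma_0$ for the exponent in the statement, and take $\kappa<\gamma_0-\alpha$. Lemma 4.3 shows that $\|X_\infty\|_{-\gamma_0}\le Ce^{\gamma k}$ on $\mathcal G_k$. By Propositions 4.2 and 6.1,
$$\nu_\varepsilon(\|\phi\|_{-\gamma_0}>Ce^{\gamma k})\le\nu_\varepsilon(\mathcal A_k^c)+2\boldsymbol\nu(\mathcal S_k\setminus\mathcal G_k)\lesssim\exp(-e^{\kappa k})\,Z .$$
This gives (2.6). Finiteness of $\nu$ and the convergence statements then follow from Theorem 2.4.

Finally, let $h$ be a non-zero constant field. By (2.5), $\log\nu(ah+B)\sim-S_\star(h)a^{\bar n}$ along $a=\lambda^\sigma$, where $S_\star(h)>0$ and $\bar n>2$. Suppose that $\nu$ were a multiple of a Gaussian measure. By translation invariance, the spatial mean of the field would be independent of its other Fourier modes. Then $\nu(ah+B)$ would either vanish for large $a$ or be bounded below by $ce^{-Ca^2}$. Both alternatives contradict the asymptotics. ∎

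## 7 Bounds Uniform in the Volume

So far we only control scales $e^k\gtrsim L^{\mathfrak b}$. Since $\mathfrak b$ is arbitrarily small, this is enough to compare different volumes up to a surface error. We keep the parameters of Section 6, and we take
$$\mathfrak b\le\frac1{4(D+3d+1)},\qquad k(L)=k_0+\lceil\mathfrak b\log(2L)\rceil .$$
We write $Z_L^\Phi$ for the mass of $\boldsymbol\nu$ on $\mathbb T_L$, with $\Phi$ as in (4.2).

**Proposition 7.1.** *If $L$ is a power of $2$ and $k(L)>i$, then*
$$|\log Z^\Phi_{2L}-2^d\log Z_L^\Phi|\lesssim L^{d-1/4}.$$

*Proof.* The scale $k=k(L)$ is admissible on both tori. Let $t=k+J_3$ for a fixed integer $J_3$ with $e^{-\gamma J_3}\le\frac18$. Set $\Lambda=e^t\asymp L^{\mathfrak b}$ and $\tilde U=U_t-\Phi$. On $\mathcal G_k\subset\mathcal S_t$ one has $\|X_t\|_t\le\frac14$. Propositions 4.2 and 6.1 therefore give, on both tori,
$$Z\asymp\mathbf E\big[e^{-\tilde U(X_t)};\|X_t\|_t\le\tfrac14\big]\asymp\mathbf E\big[e^{-\tilde U(X_t)};\|X_t\|_t\le1\big].\tag{7.1}$$
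In particular $|\log Z|\lesssim L^d\Lambda^D$, so we may assume that $L$ is large.

The torus $\mathbb T_{2L}$ and the disjoint union of $2^d$ copies of $\mathbb T_L$ are obtained from the same $2^d$ cubes by identifying faces. Call these two spaces $\mathbb T$ and $\mathbb T'$, in either order. It suffices to show that $Z(\mathbb T')\ge e^{-CL^{d-1/4}}Z(\mathbb T)$.

Let $\mathcal K=(\chi_t\Sigma_\varepsilon)^{1/2}$. Its convolution kernel satisfies $|\partial^\beta\mathcal K(x)|\lesssim\Lambda^{d+|\beta|}\langle x\rangle^{-I}$. Let $\theta\in[0,1]$ vanish within distance $\sqrt L$ of the faces and equal $1$ beyond distance $2\sqrt L$, with all derivatives of size $O(L^{-1/2})$. Given independent white noises $\xi$ and $\tilde\xi$ on the cubes, set
$$X=\mathcal K\xi\ \text{ on }\mathbb T,\qquad X'=\mathcal K(\theta\xi)+\mathcal K\big(\sqrt{1-\theta^2}\,\tilde\xi\big)\ \text{ on }\mathbb T'.$$
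Each of these has law $\mu^t$ on its own space.

We first bound $\Xi=(1-\Delta)^{-d}\xi$ on $\mathbb T$. Let $\mathbf Q$ be the probability measure proportional to $\mathbf 1_{\|X\|_t\le1/4}\,e^{-\tilde U(X)}\mathbf P$. Each component of $\Xi(x)$ has the form $\xi(f)$, where $\|f\|_{L^2}+\|\mathcal Kf\|_{L^1}+\|\mathcal Kf\|_\infty\lesssim1$. By (3.3), shifting $\xi$ by $\pm\Lambda^{-D}f$ changes $\tilde U(X)$ by $O(1)$. The Cameron–Martin formula and (7.1) then give $\int e^{\pm\Lambda^{-D}\xi(f)}d\mathbf Q\lesssim1$. By Jensen's inequality and a union bound, with $\mathbf Q$-probability at least $\frac12$,
$$\int_{\square}|\Xi|\le\Lambda^{D+1}\quad\text{for every unit lattice cube }\square.\tag{7.2}$$

Assume (7.2), and integrate by parts using $\xi=(1-\Delta)^d\Xi$. Since $\theta$ vanishes near the faces, the values of $\mathcal K(\theta\xi)$ on $\mathbb T$ and on $\mathbb T'$ differ by $O(L^{-I})$. On $\mathbb T$ we have
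$$\mathcal K(\theta\xi)(x)-\theta(x)X(x)=\int(1-\Delta_y)^d\big[\mathcal K(x-y)(\theta(y)-\theta(x))\big]\,\Xi(y)\,dy .$$
This is $O(\Lambda^{D+3d+1}L^{-1/2})=O(L^{-1/4})$ everywhere. It is $O(L^{-I})$ beyond distance $3\sqrt L$ from the faces.

The second term in $X'$ is independent of $\xi$. It lies in $E_t$, and its pointwise variance is $O(t\Lambda^{2\alpha})$. Beyond distance $3\sqrt L$ from the faces, it and its derivatives have variance $O(L^{-I})$. With probability at least $\frac12$, it is therefore bounded by $\frac14\Lambda^\gamma$ everywhere and by $L^{-1}$ in that region.

On the intersection of these events with $\{\|X\|_t\le\frac14\}$, we thus have $\|X'\|_t\le1$, and $|X'-X|\lesssim L^{-1}$ beyond distance $3\sqrt L$ from the faces. By (3.6) and (4.2), $\tilde U$ is the integral of a density of size $O(\Lambda^D)$. By the decay of the kernels and Lemma 3.1(2), the densities for $X$ and $X'$ differ by $O(\Lambda^DL^{-1})$ beyond distance $4\sqrt L$ from the faces. Hence
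$$|\tilde U(X')-\tilde U(X)|\lesssim\Lambda^DL^{d-1/2}\lesssim L^{d-1/4}.$$
We integrate $e^{-\tilde U(X')}$ over this intersection and use (7.1) on both spaces to conclude. ∎

*Proof of Theorem 2.6.* Take $\Phi=0$. By Proposition 7.1, $L^{-d}\log Z_{\varepsilon,L}$ is Cauchy along powers of $2$, uniformly in $\varepsilon$. For fixed $L$ it is bounded by (7.1), and it converges as $\varepsilon\to0$ by Theorem 2.5. This proves the first claim.

For the second, let $P_L=\nu_\varepsilon/Z_{\varepsilon,L}$, and fix integers $i\ge0$ and $j>\max(i,k_0)$. There is a power of two $L_j\gtrsim e^{j/\mathfrak b}$ with $k(L_j)=j$. On $\mathcal A_j$ one has $\|\chi_i\phi\|_\infty\le C_1e^{\gamma j}$. In (4.2) we choose
$$F_0(y)=\min\{1,(|y|-C_1e^{\gamma j})_+\},$$
so that $\Phi$ vanishes on $\mathcal A_j$.

Proposition 6.1 then gives $Z^\Phi_{L_j}\le2Z^0_{L_j}$. For $L\ge L_j$, translation invariance, Jensen's inequality and Proposition 7.1 yield
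$$\int F_0(\chi_i\phi(0))\,dP_L\le L^{-d}\log\frac{Z_L^\Phi}{Z_L^0}\lesssim L_j^{-1/4}\lesssim e^{-j/(4\mathfrak b)}.$$
For $L<L_j$ the scale $j$ is admissible, and the same bound follows directly from Proposition 6.1. Thus
$$P_L\big(|\chi_i\phi(0)|>C_1e^{\gamma j}+1\big)\lesssim e^{-j/(4\mathfrak b)}.$$
Since $\mathfrak b$ is arbitrarily small, $\|\chi_i\phi(0)\|_{L^a(P_L)}\lesssim e^{\gamma i}$ for every finite $a\ge1$. With the convention $\chi_{-1}=0$, it follows that
$$\|\phi(f)\|_{L^a(P_L)}\lesssim\sum_{i\ge0}e^{\gamma i}\|(\chi_i-\chi_{i-1})f\|_{L^1(\mathbb R^d)}.$$
The right-hand side is a continuous seminorm on Schwartz space. This gives the moment bounds and, by nuclearity, tightness. ∎

## Appendix A Two Elementary Estimates

**Lemma A.1.** *Fix $L$. If $n\ge2$, $a=\sum_i|\beta_i|$ and $n\sigma+a\le D$, then*
$$\Big|\int\prod_{i=1}^n\partial^{\beta_i}f_{j_i}\Big|\lesssim\|f\|_{H^s}^{a/s}\|f\|_{L^{\bar n}}^{n-a/s}\lesssim\mathcal E_0(f)^{(n\sigma+a)/D}.$$

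For $n=1$ the integral vanishes unless $a=0$, in which case the same bound is Hölder's inequality.

*Proof.* Let $\Delta_j$ be Littlewood–Paley projections, set $F_j=\sum_{|\beta|\le a}2^{-j|\beta|}|\partial^\beta\Delta_jf|$, and let $f^*$ be the Hardy–Littlewood maximal function of $f$. Decompose every factor. A term contributes only if its two highest frequencies are comparable. After summing over the remaining frequencies, we bound the integral by a multiple of
$$\int(f^*)^{n-2}\sum_j2^{ja}F_j^2\le\int(f^*)^{n-2}\Big(\sum_j4^{js}F_j^2\Big)^{a/2s}\Big(\sum_jF_j^2\Big)^{1-a/2s},$$
where we used $a\le2s$. Since
$$\frac a{2s}+\frac{n-a/s}{\bar n}=\frac{n\sigma+a}D\le1,$$
the claim follows from Hölder's inequality and the boundedness of the maximal and square functions on $L^{\bar n}$. ∎

**Lemma A.2.** *Let the regulator be elliptic and let $r\le\frac1{20}$.*

1. *Let $\zeta_1,\dots,\zeta_I$ be smooth functions supported in $B(0,8)$ with $\sum_j|\zeta_j|\le1$. Then*
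$$\sum_j\mathcal E_\varepsilon\big((\zeta_j)^r_xf\big)\le C\mathcal E_\varepsilon(f)+C_\zeta\,q(1/r)\|f\|_{L^2}^2,$$
*where $C$ does not depend on $I$ or on the functions $\zeta_j$.*
2. *Suppose that $f$ is supported in a ball of radius $4r$, and that $g$ vanishes within distance $ar$ of the support of $f$. Then*
$$|\langle f,Q_\varepsilon g\rangle|\le C_a\,q(1/r)\|f\|_{L^2}\sup_y\|g\|_{L^2(B(y,r))}.$$

*Proof.* The first claim is immediate for the $L^{\bar n}$ part of $\mathcal E_\varepsilon$. For the quadratic part, set $\omega(p)=q(\langle rp\rangle/r)^{1/2}$, so that $\omega^2\asymp Q_\varepsilon+q(1/r)$. One has
$$|\omega(p)-\omega(p')|\lesssim\langle r(p-p')\rangle^C\,\omega(p')\langle rp'\rangle^{-1}.$$
By Young's inequality, for $\zeta=(\zeta_j)^r_x$,
$$\|[\omega,\zeta]f\|^2_{L^2}\le C_\zeta\|\omega\langle rp\rangle^{-1}f\|^2_{L^2}\le I^{-1}\|\omega f\|_{L^2}^2+C_\zeta'\,q(1/r)\|f\|_{L^2}^2 .$$
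The last step follows by splitting the frequencies at a large multiple of $1/r$. Since $\sum_j\|(\zeta_j)^r_x\,\omega f\|_{L^2}^2\le\|\omega f\|_{L^2}^2$, the first claim follows.

For the second, note that $|\partial^\beta Q_\varepsilon|\lesssim q(\langle p\rangle)\langle p\rangle^{-|\beta|}$. A dyadic decomposition shows that, for $x\ne0$, the convolution kernel of $Q_\varepsilon$ on $\mathbb R^d$ satisfies
$$|\check Q_\varepsilon(x)|\lesssim\sum_{j\ge0}2^{jd}q(2^j)\langle2^jx\rangle^{-I}\lesssim|x|^{-d}q(1/|x|).\tag{A.1}$$
For $|x|\ge ar$ this is at most $C_aq(1/r)\,r^{-d}\langle x/r\rangle^{-d-2s}$. We extend $g$ periodically and sum over cubes of side $r$. ∎

## References

[BBD24] R. Bauerschmidt, T. Bodineau and B. Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. *Probab. Surv.* 21 (2024).

[BCCH21] Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer. Renormalising SPDEs in regularity structures. *J. Eur. Math. Soc.* 23 (2021).

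[BCG+80] G. Benfatto, M. Cassandro, G. Gallavotti, F. Nicolò, E. Olivieri, E. Presutti and E. Scacciatelli. Ultraviolet stability in Euclidean scalar field theories. *Comm. Math. Phys.* 71 (1980).

[BCHZ26] B. Bringmann, S. Cao, M. Hairer and W. Zhao. Construction of the 2D non-Abelian Yang–Mills–Higgs measure via stochastic quantisation. arXiv:2611.03640.

[BG20] N. Barashkov and M. Gubinelli. A variational method for $\Phi^4_3$. *Duke Math. J.* 169 (2020).

[BHZ19] Y. Bruned, M. Hairer and L. Zambotti. Algebraic renormalisation of regularity structures. *Invent. Math.* 215 (2019).

[CG25] I. Chevyrev and M. Gubinelli. Large field problem in coercive singular PDEs. arXiv:2510.20716.

[CH16] A. Chandra and M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

[CMW23] A. Chandra, A. Moinat and H. Weber. A priori bounds for the $\Phi^4$ equation in the full sub-critical regime. *Arch. Ration. Mech. Anal.* 247 (2023).

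[DGR23] P. Duch, M. Gubinelli and P. Rinaldi. Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. arXiv:2303.18112.

[Duc21] P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

[EW24] S. Esquivel and H. Weber. A priori bounds for the dynamic fractional $\Phi^4$ model on $\mathbb T^3$ in the full subcritical regime. Preprint (2024).

[GH21] M. Gubinelli and M. Hofmanová. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. *Comm. Math. Phys.* 384 (2021).

[GJ73] J. Glimm and A. Jaffe. Positivity of the $\phi^4_3$ Hamiltonian. *Fortschr. Phys.* 21 (1973).

[GM24] M. Gubinelli and S.-J. Meyer. The FBSDE approach to sine-Gordon up to $6\pi$. Preprint (2024).

[Hai14] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014).

[HS24] M. Hairer and R. Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. *Arch. Ration. Mech. Anal.* 248 (2024).

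[KKS92] G. Keller, C. Kopper and M. Salmhofer. Perturbative renormalization and effective Lagrangians in $\Phi^4_4$. *Helv. Phys. Acta* 65 (1992).

[LOTT24] P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. *Invent. Math.* 237 (2024).

[Nag23] H. Nagoji. Construction of the Gibbs measures associated with Euclidean quantum field theory with various polynomial interactions in the Wick renormalizable regime. arXiv:2305.19583.

[Nel66] E. Nelson. A quartic interaction in two dimensions. In *Mathematical Theory of Elementary Particles*, MIT Press (1966).

[OOT21] T. Oh, M. Okamoto and L. Tolomeo. Stochastic quantization of the $\Phi^3_3$-model. arXiv:2108.06777.

[Pol84] J. Polchinski. Renormalization and effective Lagrangians. *Nuclear Phys. B* 231 (1984).

[Rue76] D. Ruelle. Probability estimates for continuous spin systems. *Comm. Math. Phys.* 50 (1976).
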